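\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pcf}{\operatorname{pcf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\rs}{{\restriction}}
\newcommand{\cat}{{}^\frown}

\begin{document}
\title{Possible pcf algebras on every successor cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every infinite cardinal $\kappa$ we construct, in ZFC, subsets $B_\alpha$ ($\alpha<\kappa^+$) of $\kappa^+$ such that
\begin{enumerate}
\item $\alpha$ is the largest element of $B_\alpha$,
\item $\alpha\in B_\beta$ implies $B_\alpha\subseteq B_\beta$,
\item if $\lambda\le\alpha$ is a nonzero multiple of $\kappa$, then no bounded subset of $\lambda$ together with finitely many earlier $B_\beta$ covers $B_\alpha\cap\lambda$,
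\item $\kappa^+$ is the union of $\kappa$ sets, each meeting every $B_\alpha$ in at most one point.
\end{enumerate}
If $\kappa^{<\kappa}=\kappa$, the family can also be made closed under intersections. In particular, $\kappa^{<\kappa}=\kappa$ implies that there is a locally compact scattered space of width $\kappa$ and height $\kappa^+$.
\end{abstract}
\maketitle

\section{Introduction}

Shelah's theory of possible cofinalities \cite{Sh} shows that $|\pcf a|<|a|^{+4}$ for every interval $a$ of regular cardinals with $|a|<\min a$. The proof extracts from a counterexample a combinatorial structure on $|a|^{+4}$, and shows that there is no such structure (see \cite{BM}). To obtain $|\pcf a|=|a|$ in the same way, one would have to refute the corresponding structure on $|a|^+$. Jech and Shelah \cite{JS} examined the structure that the pcf generators induce on $\omega_1$ when $a$ is countable, and proved that it exists in ZFC. Their argument uses forcing and absoluteness; direct proofs were given by Komj\'ath \cite{Ko} and Mart\'{\i}nez \cite{M2}. Longer structures, still for countable $a$, can be forced: Er-rhaimini and Veli\v{c}kovi\'c \cite{EV} obtain all heights below $\omega_3$.

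In Theorem 3.1 we prove the Jech--Shelah theorem for every infinite cardinal $\kappa$ in place of $\aleph_0$, with no hypothesis beyond ZFC. The pieces of our partition meet each $B_\alpha$ in at most one point, where \cite{JS} has finitely many. The length of the family and the number of pieces are optimal.

Generators that are transitive and closed under $\pcf$ have a property not required in \cite{JS}: the intersection of two of them is a finite union of generators. In Theorem 4.1 we obtain a strong form of this property, along with all the others, whenever $2^{<\kappa}=\kappa$ and the weak square principle $\square^*_\kappa$ holds. Both assumptions follow from $\kappa^{<\kappa}=\kappa$.

Such a family yields a \emph{$\kappa$-thin-tall space}, that is, a locally compact scattered Hausdorff space with $\kappa^+$ Cantor--Bendixson levels, each of size $\kappa$. For uncountable regular $\kappa$ these spaces were obtained by Mart\'{\i}nez \cite{M1} by forcing, and by Koepke and Mart\'{\i}nez \cite{KM} from a morass. Juh\'asz, Shelah, Soukup and Szentmikl\'ossy \cite{JSSS} derived from $\kappa^{<\kappa}=\kappa$ a space of height $\kappa^+$ with $\kappa$ isolated points, but with large higher levels. They also noted that the existence of a $\kappa$-thin-tall space had been stated in error to follow from $\kappa^{<\kappa}=\kappa$. Corollary 4.2 shows that this implication is true. Thus the Continuum Hypothesis gives an $\omega_1$-thin-tall space.

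When $\kappa$ is uncountable, one may also ask that $B_\lambda$ contain a closed unbounded subset of $\lambda$, as actual generators do at uncountable cofinalities. We achieve this when $\square_\kappa$ holds as well, and show that it cannot be achieved from cardinal arithmetic alone. We do not decide whether GCH gives the intersection property at a singular $\kappa$ where $\square^*_\kappa$ fails. Nor do we claim that our families are realized by actual pcf generators.

The two constructions use no forcing and no pcf theory. The use of independent sets in Section 3 is suggested by \cite{BS} and \cite[Section 3]{JSSS2}. Section 4 uses Todor\v{c}evi\'c's function $\rho_0$ \cite{To}. It takes from \cite{JSSS} the idea of working with well-founded families closed under intersections, and of keeping a level small by identifying isomorphic initial pieces.

\section{The structure on $\kappa^+$ and its consequences}

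Throughout, $\kappa$ is an infinite cardinal, and products such as $\kappa\delta$ or $2i$ are ordinal products. The \emph{$\delta$th block} is the interval $[\kappa\delta,\kappa\delta+\kappa)$.

\begin{definition}
A \emph{$\kappa$-family} consists of subsets $B_\alpha$ ($\alpha<\kappa^+$) of $\kappa^+$ and a partition $\{A_\xi\}_{\xi<\kappa}$ of $\kappa^+$ with the following properties.
\begin{enumerate}
\item[(a)] $\max B_\alpha=\alpha$ for all $\alpha$.
\item[(b)] If $\alpha\in B_\beta$, then $B_\alpha\subseteq B_\beta$.
\item[(c)] If $\lambda=\kappa\delta$ with $\delta>0$, and if $\gamma<\lambda\le\alpha$ and $\beta_1,\dots,\beta_k<\alpha$, then
\[B_\alpha\cap\lambda\nsubseteq\gamma\cup B_{\beta_1}\cup\dots\cup B_{\beta_k}.\]
\item[(d)] $|B_\alpha\cap A_\xi|\le1$ for all $\alpha$ and $\xi$.
\item[(e)] $B_\lambda\cap\lambda$ is unbounded in $\lambda$ for every limit ordinal $\lambda<\kappa^+$.
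\end{enumerate}
The family is \emph{closed} if
\begin{enumerate}
\item[(f)] for all $\alpha,\beta$ there is a $\gamma$ with $B_\alpha\cap B_\beta=B_\gamma$.
\end{enumerate}
It has the \emph{club property} if
\begin{enumerate}
\item[(g)] for every limit $\lambda<\kappa^+$, the set $B_\lambda$ contains a closed unbounded subset of $\lambda$.
\end{enumerate}
\end{definition}

For $\kappa=\omega$, the ordinals $\lambda$ in (c) are all the countable limit ordinals, and (e) and (g) follow from (c). So an $\omega$-family has all the properties in \cite[Theorem 3.1]{JS}, with a stronger clause (d).

\begin{proposition}
Let $\{B_\alpha\}_{\alpha<\kappa^+}$, $\{A_\xi\}_{\xi<\kappa}$ be a $\kappa$-family.
\begin{enumerate}
\item In every extension of the universe in which $\kappa^+$ remains a cardinal, each unbounded subset of $\kappa^+$ has a countable subset that is not covered by finitely many $B_\alpha$.
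\item If the family is closed, then there is a $\kappa$-thin-tall space.
\item If the family has the club property, then every stationary subset of $\kappa^+$ has a stationary subset that reflects at no ordinal of uncountable cofinality.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) An unbounded set has size $\kappa^+$, so it has an infinite intersection with some $A_\xi$. By (d), any countably infinite subset of this intersection will do.

(2) Give $\kappa^+$ the topology generated by the sets $B_\alpha$ and their complements. By (a), it is Hausdorff, initial segments are open, and the least element of any set is isolated in that set. By (b) and (f), the sets
\[B_\alpha\setminus(B_{\beta_1}\cup\dots\cup B_{\beta_k}),\qquad\beta_1,\dots,\beta_k<\alpha,\]
form a neighborhood base at $\alpha$. Thus $\alpha$ is in the closure of $Z$ exactly when $Z\cap B_\alpha$ is not covered by finitely many earlier $B_\beta$. This is the rule by which pcf is computed from generators.

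Each $B_\alpha$ is compact. Indeed, let $U$ be an ultrafilter containing $B_\alpha$, and let $\gamma$ be least with $B_\gamma\in U$. By (b) and (f), $B_\beta\in U$ if and only if $\gamma\in B_\beta$. So $U$ converges to $\gamma$, and $\gamma\in B_\alpha$.

By (c), every $\alpha\ge\kappa(\varepsilon+1)$ is an accumulation point of the $\varepsilon$th block. Hence if the first $\xi$ Cantor--Bendixson levels lie below $\kappa\varepsilon$, then the next one lies below $\kappa(\varepsilon+1)$. By induction, the levels with index less than $\kappa^+$ are nonempty and have size at most $\kappa$. They exhaust the space, since every point has an open neighborhood of size at most $\kappa$. The sum of $\kappa$ copies of this space is $\kappa$-thin-tall.

(3) Every stationary set has a stationary intersection with some $A_\xi$. By (d) and (g), $A_\xi\cap\lambda$ is nonstationary in $\lambda$ whenever $\lambda$ has uncountable cofinality.
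\end{proof}

\begin{remark}
The parameters in Definition 2.1 cannot be improved, even if (d) only asks for finite intersections. The family cannot be continued to $\alpha=\kappa^+$, because $B_{\kappa^+}$ would be unbounded in $\kappa^+$ by (c) and of size at most $\kappa$ by (d). Fewer than $\kappa$ pieces do not suffice, because $B_{\kappa\kappa}$ meets $\kappa$ blocks.

Finally, suppose that the conclusion of (c) holds at a limit ordinal $\lambda=\kappa\delta+\eta$ with $0<\eta<\kappa$. Then the sets $B_\alpha\cap[\kappa\delta,\lambda)$, $\lambda\le\alpha<\kappa^+$, are pairwise distinct, so $2^{|\eta|}>\kappa$. Hence when $2^{<\kappa}=\kappa$, clause (c) cannot be extended to any further limit ordinal.
\end{remark}

\section{Existence of $\kappa$-families}

\begin{theorem}
For every infinite cardinal $\kappa$ there is a $\kappa$-family.
\end{theorem}

\begin{proof}
By Hausdorff's theorem on independent sets, there are $I_\delta\subseteq\kappa$ ($\delta<\kappa^+$) such that
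\[|I_\delta\setminus(I_{\eta_1}\cup\dots\cup I_{\eta_k})|=\kappa\quad\text{whenever }\delta\notin\{\eta_1,\dots,\eta_k\}.\]
For $0<\delta<\kappa^+$ fix a function $e_\delta$ from $\kappa$ onto $\delta$.

A \emph{type} is a finite sequence $s=\langle i,(i_1,\xi_1),\dots,(i_n,\xi_n)\rangle$, where $n\ge0$ and all the ordinals displayed are less than $\kappa$. Fix a bijection $g$ from the set of types onto $\kappa$ with $g(\langle i\rangle)=2i$. We identify the pair $(\delta,s)$ with the ordinal $\kappa\delta+g(s)$, and call $s$ the type of this ordinal. The points $(\delta,\langle i\rangle)$ are called \emph{roots}. We partition $\kappa^+$ according to type.

For $\delta>0$, the \emph{children} of $(\delta,s)$ are the points
\[\bigl(e_\delta(i),\ s\cat\langle(i,\xi)\rangle\bigr),\qquad i<\kappa,\quad\xi\in I_\delta.\]
Points of the form $(0,s)$ have no children. Let $D(x)$ be the smallest set that contains $x$ and contains the children of each of its members. Put
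\[B_x=D(x)\ \text{ if $x$ is not a root},\qquad B_{(\delta,\langle i\rangle)}=\bigcup_{j\le i}D(\delta,\langle j\rangle).\]

A child lies in a lower block than its parent and is never a root. Properties (a) and (b) follow.

Property (d): All types occurring in $D(\delta,s)$ extend $s$. A point has at most one child of a given type, and the type of a child determines the type of its parent. By induction on length, each type occurs at most once in $D(\delta,s)$. The sets $D(\delta,\langle j\rangle)$ for different $j$ have no type in common, so each type occurs at most once in every $B_x$.

Property (c): Let $x=(\delta,s)$, let $\varepsilon<\delta$, and let $z_1,\dots,z_k<x$. It suffices to find $\kappa$ points of $B_x$ in the $\varepsilon$th block that lie in no $B_{z_l}$. Let
\[F=\{\eta:(\eta,s)\in B_{z_l}\text{ for some }l\}.\]
By (d), $F$ is finite, and by (a), $\delta\notin F$. Choose $i$ with $e_\delta(i)=\varepsilon$, and consider the $\kappa$ points
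\[y_\xi=\bigl(\varepsilon,\ s\cat\langle(i,\xi)\rangle\bigr),\qquad\xi\in I_\delta\setminus\bigcup_{\eta\in F}I_\eta.\]
They are children of $x$. Suppose that $y_\xi\in B_{z_l}$ and $y_\xi\ne z_l$. As $y_\xi$ is not a root, it is a child of a member of $B_{z_l}$. That member has type $s$, so it is $(\eta,s)$ for some $\eta\in F$. Then $\xi\in I_\eta$, a contradiction. So all but at most $k$ of the points $y_\xi$ are as required.

Property (e): If $\lambda$ is a multiple of $\kappa$, apply (c) with $\alpha=\lambda$. Otherwise $\lambda=\kappa\delta+\eta$ for a limit ordinal $\eta$ with $0<\eta<\kappa$. Since $2\eta=\eta$, we have $\lambda=(\delta,\langle\eta\rangle)$, and $B_\lambda$ contains $\kappa\delta+2j$ for all $j<\eta$.
\end{proof}

\section{Existence of closed $\kappa$-families}

Recall that $\square^*_\kappa$ asserts the existence of sets $\mathcal C_\delta$, for limit $\delta<\kappa^+$, such that
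\begin{itemize}
\item $1\le|\mathcal C_\delta|\le\kappa$;
\item each $C\in\mathcal C_\delta$ is closed unbounded in $\delta$ and has order type at most $\kappa$;
\item $C\cap\gamma\in\mathcal C_\gamma$ whenever $C\in\mathcal C_\delta$ and $\gamma<\delta$ is a limit point of $C$.
\end{itemize}
The principle $\square_\kappa$ asks in addition that $|\mathcal C_\delta|=1$.

\begin{theorem}
If $2^{<\kappa}=\kappa$ and $\square^*_\kappa$ holds, then there is a closed $\kappa$-family. If moreover $\square_\kappa$ holds, then there is a closed $\kappa$-family with the club property.
\end{theorem}

\begin{corollary}
\leavevmode
\begin{enumerate}
\item If $\kappa^{<\kappa}=\kappa$, then there are a closed $\kappa$-family and a $\kappa$-thin-tall space. This applies to $\kappa=\omega$, to $\kappa=\omega_1$ under CH, and to every regular $\kappa$ under GCH.
\item A closed $\kappa$-family with the club property exists for every infinite $\kappa$ if $V=L$, and for every singular $\kappa$ if $0^\#$ does not exist.
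\item The statement ``CH holds and no closed $\omega_1$-family has the club property'' is equiconsistent with the existence of a Mahlo cardinal.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Here $\square^*_\kappa$ holds. If $\operatorname{cf}\delta<\kappa$, let $\mathcal C_\delta$ consist of all closed unbounded subsets of $\delta$ of order type less than $\kappa$. Otherwise let it consist of one such set of order type $\kappa$. Now use Theorem 4.1 and Proposition 2.2(2).

(2) In $L$, GCH holds, and so does $\square_\kappa$ for every $\kappa$ \cite{Je}. If $0^\#$ does not exist and $\kappa$ is singular, then $(\kappa^+)^L=\kappa^+$ by Jensen's Covering Theorem. Properties (a)--(g) pass from $L$ to $V$.

(3) If $\omega_2$ is not Mahlo in $L$, then $\square_{\omega_1}$ holds \cite{Je}, so under CH such a family exists. Conversely, starting from a Mahlo cardinal, Harrington and Shelah \cite{HS} force a model of CH in which every stationary subset of $\{\alpha<\omega_2:\operatorname{cf}\alpha=\omega\}$ reflects. By Proposition 2.2(3), no $\omega_1$-family has the club property there.
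\end{proof}

To prove Theorem 4.1 we define a well-founded partial order on one-to-one sequences in which any two elements have a greatest lower bound. We then restrict it to the sequences lying below the nodes of a special Aronszajn tree, and enumerate these in order type $\kappa^+$. The sets $B_\alpha$ will be the lower cones.

The tree is essentially the tree $T(\rho_0)$ of \cite{To}. We include the proof, since we need it in a particular form.

\begin{lemma}
Assume $\square^*_\kappa$. There are a set $T$ of one-to-one sequences of ordinals less than $\kappa$, closed under initial segments, a function $c:T\to\kappa$, and sequences $u_\beta\in T$ $(\beta<\kappa^+)$ such that
\begin{enumerate}
\item[(i)] $T$ has at most $\kappa$ members of each length;
\item[(ii)] $c(u)\ne c(u')$ whenever $u,u'\in T$ and $u\subsetneq u'$;
\item[(iii)] $u_\beta$ has length $\beta$, and $u_\beta\subseteq u_{\beta+1}$.
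\end{enumerate}
If $\square_\kappa$ holds, we can also arrange that
\begin{enumerate}
\item[(iv)] for each $\delta<\kappa^+$ of uncountable cofinality, $\{\gamma<\delta:u_\gamma\subseteq u_\delta\}$ contains a closed unbounded subset of $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take the entries and the values of $c$ from any sets of size $\kappa$. Choose $C_\delta\in\mathcal C_\delta$ for limit $\delta$, and let $C_{\alpha+1}=\{\alpha\}$. For $\gamma<\alpha$, the set $C_\alpha\cap\gamma$ is either finite, or the union of a finite set and a member of some $\mathcal C_{\gamma'}$ with $\gamma'\le\gamma$. So for each $\gamma$ there are at most $\kappa$ such sets.

Define $r_\alpha:\alpha\to\kappa^{<\omega}$ by recursion on $\alpha$. For $\eta<\alpha$, let $\beta=\min(C_\alpha\setminus\eta)$ and $i=\otp(C_\alpha\cap\eta)$, and put
\[r_\alpha(\eta)=\langle i\rangle\ \text{ if }\beta=\eta,\qquad r_\alpha(\eta)=\langle i\rangle\cat r_\beta(\eta)\ \text{ if }\beta>\eta.\]
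Since $\beta$ is the $i$th element of $C_\alpha$, we can recover $\eta$ from $\alpha$ and $r_\alpha(\eta)$. Thus $r_\alpha$ is one-to-one.

Given $\gamma\le\alpha$, define $\alpha=\alpha_0>\dots>\alpha_k=\gamma$ by $\alpha_{j+1}=\min(C_{\alpha_j}\setminus\gamma)$. Let $j<k$ and $\eta<\gamma$. If $C_{\alpha_j}$ meets $[\eta,\gamma)$, then $r_{\alpha_j}(\eta)$ is determined by $\eta$ and $C_{\alpha_j}\cap\gamma$. Otherwise
\[r_{\alpha_j}(\eta)=\langle\otp(C_{\alpha_j}\cap\gamma)\rangle\cat r_{\alpha_{j+1}}(\eta).\]
Hence $r_\alpha\rs\gamma$ is determined by $\gamma$ and the finite sequence $\langle C_{\alpha_j}\cap\gamma:j<k\rangle$. So for each $\gamma$ there are at most $\kappa$ sequences $r_\alpha\rs\gamma$.

Suppose that $\gamma$ is a limit ordinal. Let $j\le k$ be least such that $C_{\alpha_j}\cap\gamma$ is unbounded in $\gamma$, and put
\[\sigma=\langle\otp(C_{\alpha_l}\cap\gamma):l<j\rangle,\qquad\zeta=\otp(C_{\alpha_j}\cap\gamma).\]
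For all large $\eta<\gamma$, the sequence $r_\alpha(\eta)$ begins with $\sigma\cat\langle\otp(C_{\alpha_j}\cap\eta)\rangle$. The ordinals $\otp(C_{\alpha_j}\cap\eta)$ converge to $\zeta$ without reaching it. So $\sigma$ is the longest sequence with which $r_\alpha(\eta)$ begins for all large $\eta<\gamma$, and the pair $(\sigma,\zeta)$ depends only on $r_\alpha\rs\gamma$. We let $c(r_\alpha\rs\gamma)=(\sigma,\zeta)$. Now $\alpha$ and $\sigma$ determine $\alpha_j$, and $\gamma$ is the supremum of the first $\zeta$ elements of $C_{\alpha_j}$. Thus distinct initial segments of $r_\alpha$ of limit length receive distinct values.

Take new symbols $*_0,*_1,\dots$. For $\delta$ zero or a limit ordinal, let
\[u_{\delta+n}=r_\delta\cat\langle *_0,\dots,*_{n-1}\rangle,\]
and let $T$ be the set of all initial segments of the $u_\beta$. We have already defined $c$ on the members of $T$ of limit length. On a member of successor length let $c$ be its last entry, and give the empty sequence a value of its own; we regard these three kinds of values as distinct. Then (i)--(iii) hold.

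If the $C_\delta$ form a $\square_\kappa$-sequence and $\gamma<\delta$ is a limit point of $C_\delta$, then $C_\delta\cap\gamma=C_\gamma$, and so $r_\delta\rs\gamma=r_\gamma$. This gives (iv).
\end{proof}

\begin{definition}
A \emph{word} is a one-to-one sequence of ordinals less than $\kappa$, of length less than $\kappa^+$. For entries $a,b$ of a word $x$, write $a\trianglelefteq_x b$ if $a\le b$ and $a$ occurs in $x$ no later than $b$.

For words $x$ and $y$, write $y\preceq x$ if $y$ is a subsequence of $x$ and $\ran y$ is downward closed under $\trianglelefteq_x$. In other words, $y$ arises from $x$ by deleting entries, subject to the rule that when an entry is deleted, so are all later and larger entries.

If $x$ has length $\kappa\beta+j$ with $j<\kappa$, we call $\beta$ the \emph{stage} of $x$. The \emph{trunk} of $x$ is $x\rs\kappa\beta$, the remainder of $x$ is its \emph{tail}, and we write $\ell(x)=j$.
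\end{definition}

The relation $\preceq$ is a partial order, and every initial segment of $x$ is $\preceq x$. Note that if $y\preceq x$, $z\preceq x$ and $\ran y\subseteq\ran z$, then $y\preceq z$.

\begin{lemma}
The order $\preceq$ is well-founded, and any two words $x,x'$ have a greatest lower bound $x\wedge x'$.
\end{lemma}

\begin{proof}
Suppose that $x_0\succ x_1\succ\cdots$, and choose $a_n\in\ran x_n\setminus\ran x_{n+1}$. Every infinite sequence of ordinals has an infinite nondecreasing subsequence. Applying this to the $a_n$ and then to their positions in $x_0$, we find $m<n$ with $a_m\trianglelefteq_{x_0}a_n$. But $a_n\in\ran x_{m+1}$ and $x_{m+1}\preceq x_0$, so $a_m\in\ran x_{m+1}$, a contradiction.

Let $d$ be the union of the ranges of all common lower bounds of $x$ and $x'$. It is downward closed under both $\trianglelefteq_x$ and $\trianglelefteq_{x'}$. We claim that $x$ and $x'$ list $d$ in the same order. Let $a<b$ be in $d$, and choose $y\preceq x,x'$ with $b\in\ran y$. If $a\in\ran y$, then both $x$ and $x'$ order $a$ and $b$ as $y$ does. If $a\notin\ran y$, then neither $a\trianglelefteq_x b$ nor $a\trianglelefteq_{x'}b$ holds, so $a$ comes after $b$ in both words. This proves the claim. The word that lists $d$ in this order is the greatest lower bound.
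\end{proof}

\begin{lemma}
Let $y\preceq x$, and let $\beta$ be the stage of $y$.
\begin{enumerate}
\item $y=(x\rs\gamma)\cat s$, where $\gamma\ge\kappa\beta$ and the entries of $s$ are bounded below $\kappa$. In particular, the trunk of $y$ is an initial segment of the trunk of $x$.
\item The number of words $z\preceq x$ that have the same stage as $x$ is at most the number of finite subsets of $\ell(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear if $y=x$. Otherwise let $\gamma$ be the first position such that $a=x(\gamma)$ is missing from $y$. Then $y=(x\rs\gamma)\cat s$, and all entries of $s$ are less than $a$. So $s$ has length less than $\kappa$, and $y$ has length less than $\gamma+\kappa$. If $\gamma<\kappa\beta$, then $\gamma+\kappa\le\kappa\beta$, contrary to the definition of $\beta$.

(2) Such a word $z$ is determined by the set of $\trianglelefteq_x$-minimal elements of $\ran x\setminus\ran z$. By (1), these lie in the tail of $x$. They are pairwise $\trianglelefteq_x$-incomparable, so in the order of their occurrence in $x$ they form a decreasing sequence of ordinals. Hence there are finitely many of them.
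\end{proof}

From now on assume $2^{<\kappa}=\kappa$, and fix $T$, $c$ and $u_\beta$ as in Lemma 4.3. Split $\kappa$ into $\kappa$ disjoint sets of size $\kappa$, and let $\langle\pi(\xi,i):i<\kappa\rangle$ be the increasing enumeration of the $\xi$th set. For $u\in T$ of length $\beta$, define a word $\hat u$ of length $\kappa\beta$ by
\[\hat u(\kappa\gamma+i)=\pi(u(\gamma),i)\qquad(\gamma<\beta,\ i<\kappa).\]
Then $u\subseteq u'$ if and only if $\hat u\subseteq\hat u'$. Let
\[X=\{y:y\preceq\hat u\text{ for some }u\in T\},\]
and let $X_\beta$ be the set of members of $X$ of stage $\beta$. The set $X$ is downward closed, hence closed under $\wedge$. By Lemma 4.6(1), the trunk of each $y\in X_\beta$ equals $\hat v$ for a unique $v=v(y)\in T$ of length $\beta$.

For $i<\kappa$ let
\[w_{\beta,i}=\hat u_{\beta+1}\rs(\kappa\beta+i).\]
These words form an increasing chain in $X_\beta$, which we call the \emph{spine} of $X_\beta$. By Lemma 4.3(iii), $w_{\beta,0}=\hat u_\beta$. The tail of $w_{\beta,i}$ is an increasing sequence. So by Lemma 4.6(1), the only members of $X_\beta$ below $w_{\beta,i}$ are the $w_{\beta,j}$ with $j\le i$.

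\begin{lemma}
$|X_\beta|=\kappa$ for every $\beta<\kappa^+$.
\end{lemma}

\begin{proof}
The spine has size $\kappa$. Conversely, each $y\in X_\beta$ has the form $(\hat u\rs\gamma)\cat s$, where $u\in T$, $\gamma<\kappa(\beta+1)$, and $s$ is a word whose entries are bounded below $\kappa$. We may assume that $u$ has length at most $\beta+1$. By Lemma 4.3(i) there are at most $\kappa$ choices for $\hat u\rs\gamma$, and there are at most $2^{<\kappa}=\kappa$ choices for $s$.
\end{proof}

\begin{lemma}
There is a well-ordering of $X_\beta$ of type $\kappa$ that extends $\preceq$ and has the following properties.
\begin{enumerate}
\item If $\eta<\kappa$ is zero or a limit ordinal, then the $\eta$th element is $w_{\beta,\eta}$.
\item For every limit ordinal $\eta\le\kappa$, the positions of the $w_{\beta,i}$, $i<\eta$, form a closed unbounded subset of $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
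Write $X_\beta=\{z_j:j<\kappa\}$ without repetitions. For $y\in X_\beta$, let $f(y)$ be the least $i<\kappa$ such that $y\preceq z_j$ for some $j\le i$ with $\ell(z_j)\le i$. Then $y\preceq y'$ implies $f(y)\le f(y')$. By Lemma 4.6(2), each set $\{y\in X_\beta:f(y)\le i\}$ has size less than $\kappa$.

Order $X_\beta$ first by $f$, then by rank in the well-founded order $\preceq$, and then by the index $j$. This well-ordering extends $\preceq$, and its proper initial segments have size less than $\kappa$, so it has type $\kappa$. Let $g(y)$ be the position of $y$ in it. The initial segments of $y$ of stage $\beta$ form a chain of type $\ell(y)+1$, so $g(y)\ge\ell(y)$.

Now define a one-to-one function $h:X_\beta\to\kappa$ by
\[h(w_{\beta,i})=2i,\qquad h(y)=2g(y)+1\ \text{ if $y$ is not in the spine}.\]
We check that $y\prec y'$ implies $h(y)<h(y')$. This is clear if both words are in the spine, or if neither is. If $y'$ is in the spine, then so is $y$. In the remaining case $y=w_{\beta,i}$ and $y'$ is not in the spine. Then $i\le\ell(y')\le g(y')$, as required.

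Order $X_\beta$ by $h$. The range of $h$ contains all the ordinals $2i$, $i<\kappa$. Hence for $\eta$ zero or a limit ordinal, the words $y$ with $h(y)\in[\eta,\eta+\omega)$ occupy exactly the positions in $[\eta,\eta+\omega)$. The first of them is $w_{\beta,\eta}$, and they include $w_{\beta,\eta+n}$ for every $n$. Both (1) and (2) follow.
\end{proof}

Let $x_{\kappa\beta+j}$ be the $j$th element of $X_\beta$ in the ordering of Lemma 4.8, and define
\[B_\alpha=\{\gamma<\kappa^+:x_\gamma\preceq x_\alpha\}.\]
If $y\preceq x$, then the stage of $y$ is at most that of $x$. So the enumeration of $X$ extends $\preceq$, and (a) holds. Property (b) is the transitivity of $\preceq$, and (f) follows from Lemma 4.5.

\begin{lemma}
The sets $B_\alpha$ satisfy \textup{(c)}.
\end{lemma}

\begin{proof}
Let $\gamma<\lambda=\kappa\delta\le\alpha$ and $\beta_1,\dots,\beta_k<\alpha$. Put $x=x_\alpha$, and let $\varepsilon<\delta$ be the index of the block containing $\gamma$. For $\xi<\kappa$, let $y_\xi$ be the subsequence of $x$ consisting of the entries that occur before position $\kappa\varepsilon$ or are less than $\xi$. These entries form a $\trianglelefteq_x$-downward closed set, so $y_\xi\preceq x$. Fewer than $\kappa$ of them occur at positions $\ge\kappa\varepsilon$, so $y_\xi\in X_\varepsilon$.

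Since $\beta_l<\alpha$, we have $x\npreceq x_{\beta_l}$. So some entry $a_l$ of $x$ is missing from $x\wedge x_{\beta_l}$. If $\xi>a_l$, then $a_l$ is an entry of $y_\xi$, and therefore $y_\xi\npreceq x_{\beta_l}$.

The word $x$ has $\kappa$ entries at positions $\ge\kappa\varepsilon$. Hence there are $\kappa$ distinct words $y_\xi$ with $\xi>a_1,\dots,a_k$. One of them is $x_\nu$ for some $\nu$ with $\gamma\le\nu<\kappa(\varepsilon+1)$. Then $\nu\in B_\alpha\cap\lambda$ and $\nu\notin\gamma\cup B_{\beta_1}\cup\dots\cup B_{\beta_k}$.
\end{proof}

\begin{lemma}
There is a partition $\{A_\xi\}_{\xi<\kappa}$ of $\kappa^+$ satisfying \textup{(d)}.
\end{lemma}

\begin{proof}
Give $\nu=\kappa\beta+j$, where $j<\kappa$, the color $(c(v(x_\nu)),j)$. Exactly $\kappa$ colors are used; let the $A_\xi$ be the color classes. Suppose that $\nu,\nu'\in B_\alpha$ have the same color. By Lemma 4.6(1), both $v(x_\nu)$ and $v(x_{\nu'})$ are initial segments of $v(x_\alpha)$. By Lemma 4.3(ii) they are equal. So $\nu$ and $\nu'$ lie in the same block. They also have the same position in it, so $\nu=\nu'$.
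\end{proof}

\begin{lemma}
The sets $B_\alpha$ satisfy \textup{(e)}. If clause \textup{(iv)} of Lemma 4.3 holds, they satisfy \textup{(g)}.
\end{lemma}

\begin{proof}
Let $\lambda<\kappa^+$ be a limit ordinal. If $\lambda=\kappa\beta+\eta$ with $0<\eta<\kappa$, then $x_\lambda=w_{\beta,\eta}$, which lies above $w_{\beta,i}$ for all $i<\eta$. If $\lambda=\kappa(\beta+1)$, then $x_\lambda=\hat u_{\beta+1}$, which lies above $w_{\beta,i}$ for all $i<\kappa$. In both cases $B_\lambda$ contains a closed unbounded subset of $\lambda$, by Lemma 4.8(2).

Now let $\lambda=\kappa\delta$, where $\delta$ is a limit ordinal. By Lemma 4.9, $B_\lambda\cap\lambda$ is unbounded in $\lambda$. This completes the proof of (e), and gives (g) when $\operatorname{cf}\delta=\omega$. Suppose that $\operatorname{cf}\delta>\omega$ and that (iv) holds. For all $\gamma$ in a closed unbounded subset of $\delta$ we have
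\[x_{\kappa\gamma}=\hat u_\gamma\preceq\hat u_\delta=x_\lambda.\]
The corresponding ordinals $\kappa\gamma$ form a closed unbounded subset of $\lambda$ contained in $B_\lambda$.
\end{proof}

Thus the sets $B_\alpha$ and $A_\xi$ form a closed $\kappa$-family, which has the club property if we start from a $\square_\kappa$-sequence. Theorem 4.1 is proved.

\end{document}
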